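\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=90pt]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\uD}{\underline{D}}
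\newcommand{\hO}{\widehat{\mathcal{O}}}
\newcommand{\vp}{\varphi}
\newcommand{\ep}{\epsilon}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\sep}{\mathrm{sep}}
\newcommand{\rig}{\mathrm{rig}}
\newcommand{\st}{\mathrm{st}}

\title[Semistable Hodge--Pink theory of Anderson modules]
{Semistable Hodge--Pink Theory of Anderson Modules:\\ the monodromy theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this article we extend Fontaine's theory in equal characteristic from good reduction to arbitrary reduction. We prove the analog of the $p$-adic local monodromy theorem: a $\vp$-module over the Robba ring of $k((z))$ whose iterative connection converges is quasi-unipotent. It follows that a $z$-adic Galois representation is de Rham if and only if it is potentially semistable.

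We also prove the analog of the Colmez--Fontaine theorem. Semistable representations are equivalent to weakly admissible $z$-isocrystals with a Hodge--Pink structure and a finite family of monodromy operators.

Consequently, after a tame extension, the rational Tate module of every abelian Anderson module at the characteristic prime is described by such an object. Furthermore, we classify the representations of bounded ramification, and we show that a global representation which is de Rham or of bounded ramification at the appropriate places comes from an Anderson motive with $z$-adic coefficients.
\end{abstract}

\maketitle

\section{Introduction}

Two theorems allow $p$-adic Hodge theory to treat varieties with bad reduction. Colmez and Fontaine \cite{CF} classified semistable representations by weakly admissible filtered $(\vp,N)$-modules. Berger \cite{Be02} showed that de Rham representations are potentially semistable, by reducing this to the $p$-adic local monodromy theorem of Andr\'e, Kedlaya and Mebkhout \cite{Andre,Ke04,Me}.

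In equal characteristic, Genestier--Lafforgue \cite{GL} and Hartl \cite{Ha} built the crystalline part of the theory (cf.\ also \cite{HK}). They classified local shtukas by weakly admissible $z$-isocrystals with Hodge--Pink structure, and this describes the Tate modules of Anderson modules with good reduction. Recently Pandit and Saha \cite{PS}, continuing \cite{BS}, used delta characters to attach a $z$-isocrystal with Hodge--Pink structure $\mathbf{H}_\delta(E)$ to an abelian Anderson module $E$ over a complete discrete valuation ring. They obtain weak admissibility for Drinfeld modules, and recover the Tate module for the Carlitz module. All these constructions start from a good integral model.

For bad reduction, the known results mainly concern primes other than the residual characteristic. Gardeyn \cite{Ga} constructed semistable filtrations on analytic $\tau$-sheaves away from finitely many primes. Mornev \cite{Mo1} proved that the Tate modules of a Drinfeld module at the other primes have bounded ramification, and he has lectured on local monodromy for general $A$-motives \cite{Mo2}. To our knowledge, neither the Colmez--Fontaine theorem beyond the crystalline case nor the monodromy theorem over the Robba ring has had an analog in equal characteristic.

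In the present article we prove both. Hence every abelian Anderson module, with no condition on its reduction, has a weakly admissible object which recovers its rational Tate module over a tame extension. Our objects are built from the motive of $E$, and we do not compare them with $\mathbf{H}_\delta(E)$.

\subsection{Notations and local setup}\label{setup}
Let $q$ be a power of a prime $p$ and let $k\supset\FF_q$ be a perfect field. Put $R=k[[u]]$ and $K=k((u))$, with valuation $v(u)=1$ and absolute Galois group $G_K$. Fix $0\neq\zeta\in uR$. For $e$ prime to $p$ put $K_e=K(u^{1/e})$. A \emph{representation} is a continuous representation of $G_K$ on a finite dimensional $\FF_q((z))$-vector space. We use the rings
$$F=k((z)),\qquad \fS=k[[u,z]],\qquad \fB=\fS[1/uz],\qquad \cE=K((z)),\qquad F((u)),$$
and the Robba ring $\cR$ over $F$ in the variable $u$ (cf.\ Section \ref{rings}). On each of them $\sigma$ acts by $z\mapsto z$, $u\mapsto u^q$ and $a\mapsto a^q$ for $a\in k$.

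A \emph{$\vp$-module} over such a ring is a finite free module with a $\sigma$-semilinear map $\vp$ taking a basis $\be$ to a basis $\be P$. We call $P$ the \emph{Frobenius matrix}. A $\vp$-module over an $F$-algebra is \emph{constant} if one can take $P\in\GL_d(F)$, and \emph{unipotent} if it is a successive extension of constant ones. A $\vp$-module over $\cE$ is \emph{\'etale} if one can take $P\in\GL_d(K[[z]])$. The functor
$$\bD(V)=(K^{\sep}((z))\otimes V)^{G_K}$$
is an equivalence from representations to \'etale $\vp$-modules over $\cE$ (apply \cite[Proposition 4.1.1]{Katz} modulo powers of $z$).

\begin{definition}
A \emph{meromorphic local shtuka with leg $\zeta$} is a finite free $\fB$-module $\fM$ with an isomorphism $(\sigma^*\fM)[\frac1{z-\zeta}]\simeq\fM[\frac1{z-\zeta}]$ such that $\cE\otimes\fM$ is \'etale. We write $V(\fM)$ for the corresponding representation. We say that $\fM$ \emph{has no leg} if $P\in\GL_d(\fB)$. We call $\fM$ and $V(\fM)$ \emph{semistable} if $F((u))\otimes\fM$ is unipotent.
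\end{definition}

The \emph{crystalline} representations of \cite{HK} are those for which one can take $P\in\GL_d(\fS[\frac1{z-\zeta}])$. Let $J$ be the set of positive integers not divisible by $q$.

\begin{definition}
A \emph{$(\vp,N)$-isocrystal} is a finite dimensional $F$-vector space $D$ with a $\sigma$-semilinear bijection $\Phi$ and linear endomorphisms $N_j$ ($j\in J$), almost all zero, which admits a filtration $0=D_0\subset\dots\subset D_s=D$ with $\Phi D_i=D_i$ and $N_jD_i\subset D_{i-1}$. Morphisms are the linear maps commuting with $\Phi$ and all $N_j$.
\end{definition}

No relation between these operators is imposed. For a ring $B\supset F[u^{-1}]$ with an action of $\sigma$, let $D_B$ be the $\vp$-module $B\otimes_FD$ with
\begin{equation}\label{phiD}
\vp_D=\Big(1+\sum_{j\in J}u^{-j}N_j\Big)\circ(\sigma\otimes\Phi).
\end{equation}

Embed $F$ in $K[[z-\zeta]]$ by $z\mapsto\zeta+(z-\zeta)$ and put $\fp_D=K[[z-\zeta]]\otimes_FD$. A \emph{Hodge--Pink structure} on $D$ is a $K[[z-\zeta]]$-lattice $\fq$ in $\fp_D[\frac1{z-\zeta}]$. (This is the notion of \cite{Ha,PS} once $\sigma^*D$ is identified with $D$ by $\Phi$.) Morphisms of pairs $\uD=(D,\fq)$ are required to map lattice into lattice. Define $t_N$ and $t_H$ by
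$$t_N(\uD)=\ord_z\det\Phi,\qquad \det\fq=(z-\zeta)^{-t_H(\uD)}\det\fp_D.$$
We call $\uD$ \emph{weakly admissible} if $t_H(\uD)=t_N(\uD)$, and $t_H(\uD')\leq t_N(\uD')$ for every subspace $D'$ stable under $\Phi$ and all $N_j$, endowed with the lattice $\fq\cap\fp_{D'}[\frac1{z-\zeta}]$.

Finally, every $\vp$-module over $\cR$ carries a canonical iterative connection $\nabla$. We call it a \emph{$(\vp,\nabla)$-module} if the Taylor series of $\nabla$ is defined on one annulus and has positive radius of convergence on each circle of that annulus (Definition \ref{defnabla}). Let $\cE^\dagger\subset\cR$ be the field of bounded elements, which is also a subfield of $\cE$, and put
$$\ell=\prod_{n\geq0}(1-\zeta^{q^n}/z).$$
This function plays the role of Fontaine's $t$. We take Berger's description of de Rham representations in \cite{Be02} as our definition.

\begin{definition}
A representation $V$ is \emph{de Rham} if $\bD(V)=\cE\otimes\bD^\dagger(V)$ for a $\vp$-module $\bD^\dagger(V)$ over $\cE^\dagger$, and if $\bD_{\rig}(V):=\cR\otimes\bD^\dagger(V)$ admits a $\vp$-equivariant isomorphism $\bD_{\rig}(V)[1/\ell]\simeq\cN[1/\ell]$ for some $(\vp,\nabla)$-module $\cN$.
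\end{definition}

\subsection{Statement of main results}
Our first main result is the local monodromy theorem.

\begin{theorem}\label{thm1}
Let $M$ be a $(\vp,\nabla)$-module over $\cR$. After replacing $u$ by $u^{1/e}$ for some $e$ prime to $p$, we have $M\simeq D_\cR$ for a $(\vp,N)$-isocrystal $D$, unique up to isomorphism. In particular $M$ becomes unipotent.
\end{theorem}

The second is the analog of the Colmez--Fontaine theorem.

\begin{theorem}\label{thm2}
There is an equivalence $\bD_{\st}$ from the category of semistable representations to the category of weakly admissible $(\vp,N)$-isocrystals with Hodge--Pink structure. It preserves dimensions. Moreover, if $\bD_{\st}(V)=(D,\fq)$, then:
\begin{enumerate}
\item $V$ is crystalline if and only if all $N_j$ vanish.
\item $V$ comes from a semistable shtuka with no leg if and only if $\fq=\fp_D$.
\end{enumerate}
\end{theorem}

Together they give the following. Note that a purely inseparable extension does not change $G_K$.

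\begin{theorem}\label{thm3}
For a representation $V$ the following are equivalent.
\begin{enumerate}
\item[(a)] $V$ is de Rham.
\item[(b)] $V$ is semistable over $K(u^{1/eq^m})$ for some $e$ prime to $p$ and some $m\geq0$.
\item[(c)] $V\simeq V(\fM)$ for a meromorphic local shtuka $\fM$ over $K$ with leg $\zeta^{q^m}$, for some $m\geq0$.
\end{enumerate}
\end{theorem}

No separable wild extension is needed in (b), because the $N_j$ absorb wild ramification. The next result makes this precise. We say that $V$ has \emph{bounded ramification} if some upper ramification group $G_K^s$ acts trivially.

\begin{theorem}\label{thm4}
A representation has bounded ramification if and only if it comes from a meromorphic local shtuka with no leg. This holds if and only if it is semistable over some $K_e$ with $\fq=\fp_D$.
\end{theorem}

Thus, up to tame extension, these representations are classified by the $(\vp,N)$-isocrystals with $t_N=0$ all of whose subobjects have $t_N\geq0$. They need not be quasi-unipotent (Example \ref{exirr}).

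Now let $A$ be the ring of functions regular outside a closed point $\infty$ on a smooth projective geometrically connected curve over $\FF_{q_0}$. Let $\theta:A\to R$ be an injective $\FF_{q_0}$-algebra map such that $\fp=\theta^{-1}(uR)$ is non-zero. Take $\FF_q=A/\fp\subset k$, $z\in\fp\setminus\fp^2$ and $\zeta=\theta(z)$.

\begin{theorem}\label{thm5}
Let $E$ be an abelian Anderson $A$-module of rank $r$ over $K$, with arbitrary reduction. The dual $V_\fp(E)^*$ of its rational Tate module is de Rham, and it is semistable over some $K_e$.

In particular, $E$ has a functorial weakly admissible $(\vp,N)$-isocrystal with Hodge--Pink structure of rank $r$ over $K_e$, which determines $V_\fp(E)$ as a $G_{K_e}$-module and is determined by it.
\end{theorem}

We prove this for all $A$-motives in Theorem \ref{motive}. We also show there that the $(\vp,N)$-isocrystals at the different primes of $A$, including $\fp$, come from a single object.

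Our last result says that these local conditions force algebraicity. Let $L$ be the function field of a smooth projective geometrically connected curve $X$ over $\FF_q$, and let $\zeta\in L$ be non-constant. A \emph{motive with $z$-adic coefficients and leg $\zeta$} is a finite projective module $M$ over the uncompleted tensor product $L\otimes_{\FF_q}\FF_q[[z]]$, with an isomorphism $(\sigma^*M)[\frac1{z-\zeta}]\simeq M[\frac1{z-\zeta}]$. Its \emph{realization} is $(L^{\sep}((z))\otimes M)^{\vp=1}$.

\begin{theorem}\label{thm6}
A continuous finite dimensional $\FF_q((z))$-representation of $G_L$ is the realization of a motive with $z$-adic coefficients and leg $\zeta^{q^m}$, for some $m\geq 0$, if and only if it is unramified almost everywhere, de Rham at the zeros of $\zeta$, and of bounded ramification at the other places.
\end{theorem}

This is a statement of Fontaine--Mazur type. One cannot ask for coefficients in $\FF_q[z]$, since one may twist by a character of $G_{\FF_q}$ with a transcendental value.

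Several ideas below are borrowed. Weak admissibility is related to slopes as in Berger \cite{Be08}, Kisin \cite{Ki} and \cite{GL,Ha}. Proposition \ref{triangular} is the Newton polygon argument for Mahler equations (cf.\ \cite{Ro}, and \cite{Ga} for $\tau$-sheaves), and Lemma \ref{dwork} is Dwork's trick. The normal form \eqref{phiD} is modelled on Artin--Schreier theory and its nilpotent version \cite{Ab}. The main new step is the proof of Theorem \ref{thm1}. We apply Cartier projectors to Frobenius eigenvectors over the perfection. The convergence of $\nabla$ then forces the resulting sections to be meromorphic at the centre of the disc, where the formal theory applies.

\section{The Robba ring, $\vp$-modules and slopes}

In this section we recall the results on $\vp$-modules that will be used later.

\subsection{Rings of analytic functions}\label{rings}
Fix a $z$-adic absolute value on $F$. All radii $\rho<1$ lie in $|z|^{\mathbb{Q}}$. For $f=\sum a_iu^i$ with $a_i\in F$ put $|f|_\rho=\sup|a_i|\rho^i$, so that $|\sigma f|_\rho=|f|_{\rho^q}$. Let $\cO\subset F[[u]]$ be the ring of series converging on the disc $|u|<1$. Let $\cR_\rho$ be the ring of Laurent series converging on $\rho\leq|u|<1$. We put
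$$\cR=\bigcup_\rho\cR_\rho,\qquad \cM=\Frac\cO,\qquad\cQ=\Frac\cR .$$
Note that $\cM$ is a subfield of both $\cQ$ and $F((u))$.

By Lazard's theory \cite{La}, the rings $\cO$, $\cR_\rho$ and $\cR$ are B\'ezout domains, vector bundles on the disc are free, and $\cM$ is the field of meromorphic functions on the disc. The units of $\cR$ are the non-zero elements of $\cE^\dagger$. Inside $\cE$, the field $\cE^\dagger$ consists of the series $\sum b_nz^n$ with $v(b_n)\geq-c(|n|+1)$ for some $c$. It is dense in $\cE$, and $\cO\cap\cE^\dagger=\fS[1/z]$.

The element $z-\zeta^{q^n}$ defines a closed point $x_n$ of the disc, with completed local ring $\hO_n=K[[z-\zeta^{q^n}]]$. These points tend to the boundary and are the zeros of $\ell$. The map $\sigma:\hO_n\to\hO_{n+1}$ is faithfully flat and takes a uniformizer to a uniformizer. We have
\begin{equation}\label{ell}
\ell/\sigma(\ell)=(z-\zeta)/z\in\cR^\times .
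\end{equation}

An \emph{\'etale lattice} in a $\vp$-module over $\cE$ is the $K[[z]]$-span of a basis with $P\in\GL_d(K[[z]])$.

\begin{lemma}\label{factor}
\begin{enumerate}
\item $\GL_d(\cR)=\GL_d(\cO)\GL_d(\cE^\dagger)$.
\item Let $g\in\fS\setminus z\fS$. If a $\vp$-module over $\cE$ has a basis with Frobenius matrix in $\GL_d(\fS[1/zg])$, then every \'etale lattice in it has a basis with Frobenius matrix in $\GL_d(\fS[1/g])$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A matrix $Y\in\GL_d(\cR_\rho)$ glues the trivial bundles on $|u|<1$ and on $\rho\leq|u|\leq\infty$ to a bundle on $\mathbb{P}^1_F$. This bundle is algebraic and is a sum of line bundles. Hence $Y=U\,\mathrm{diag}(u^{n_i})\,W$, where $U\in\GL_d(\cO)$ and $W$ is invertible on $\rho\leq|u|\leq\infty$. The entries of $W$ lie in $\cE^\dagger$.

(2) Use the given basis to identify the module with $\cE^d$, and let $\Lambda$ be the lattice. The $\fS$-module $\Lambda^+=\Lambda\cap\fS[1/z]^d$ lies between $z^a\fS^d$ and $z^{-a}\fS^d$ for some $a$. Also $\Lambda^+/z\Lambda^+$ embeds in $\Lambda/z\Lambda$, so it is free over $R$. Hence $\Lambda^+$ is free of rank $d$, and a basis of it is a basis of both $\Lambda$ and $\fS[1/z]^d$. In this basis $P^{\pm1}$ has entries in $\fS[1/zg]\cap K[[z]]=\fS[1/g]$.
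\end{proof}

\subsection{\'Etale $\vp$-modules}
A $\vp$-module over $\cE^\dagger$ or $\cR$ is \emph{\'etale} if one can take $P\in\GL_d(\cE^\dagger\cap K[[z]])$. By density, a $\vp$-module over $\cE^\dagger$ is \'etale as soon as it becomes so over $\cE$. The \emph{degree} of a $\vp$-module over $\cR$ is $\ord_z\det P$, computed in $\cE^\dagger\subset K((z))$. The next result is Kedlaya's slope theorem, which allows a coefficient field of any characteristic.

\begin{theorem}[{\cite[\S\S1.4--1.7, in particular Theorem 1.7.1]{Ke08}}]\label{slope}
Base change is an equivalence from \'etale $\vp$-modules over $\cE^\dagger$ to \'etale $\vp$-modules over $\cR$. A $\vp$-module over $\cR$ is \'etale if and only if it has degree $0$ and all its saturated $\vp$-submodules have degree $\geq0$.
\end{theorem}

\begin{lemma}\label{daggerff}
Base change from \'etale $\vp$-modules over $\cE^\dagger$ to those over $\cE$ is fully faithful. In particular $\bD^\dagger(V)$ is unique when it exists.
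\end{lemma}

\begin{proof}
Passing to the internal Hom, we must show that a solution $y=\sum_{n\geq0}y_nz^n\in K[[z]]^d$ of $\sigma(y)=P^{-1}y$ has entries in $\cE^\dagger$. Here $P^{-1}=\sum_{n\geq0}B_nz^n$ with $v(B_n)\geq-c(n+1)$ and $c\geq0$. We have
$$q\,v(y_n)\geq\min_{j\leq n}\big(v(y_j)-c(n-j+1)\big).$$
We claim that $v(y_n)\geq-c(n+1)$. If the minimum is attained at $j=n$, then $v(y_n)\geq-c/(q-1)$. Otherwise $q\,v(y_n)\geq-c(n+2)$ by induction. Both cases give the claim.
\end{proof}

\subsection{The perfect Robba ring}
Let $\widetilde\cR_\rho$ be the ring of series $\sum_{\alpha\in\ZZ[1/p]}a_\alpha u^\alpha$ with $a_\alpha\in F$ such that the family $|a_\alpha|r^\alpha$ tends to $0$ for each $r\in[\rho,1)$. Put $\widetilde\cR=\bigcup\widetilde\cR_\rho$.

\begin{theorem}[{Kedlaya--Liu; \cite[Theorem II.2.6]{FS}}]\label{ample}
Let $M$ be a $\vp$-module over $\cR$. There is $c\in z^\ZZ$ such that no non-zero linear form on $\widetilde\cR\otimes M$ vanishes on all the vectors $w$ with $\vp(w)=cw$.
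\end{theorem}

Indeed, let $\widetilde K$ be the completed perfection of $K$. Then $\widetilde\cR_\rho$ is the ring of functions on a punctured disc around $z=0$ over $\widetilde K$. So $M$ defines a vector bundle on the Fargues--Fontaine curve attached to $\widetilde K$ and $\FF_q((z))$. The cited theorem says that its twist by $\cO(n)$ is globally generated for large $n$, and the global sections of the twist are the eigenvectors above.

\section{$(\vp,N)$-isocrystals and their $\vp$-modules}\label{formal}

In this section we classify $\vp$-modules over $F((u))$ and over $\cM$ up to tame extension. The arguments over $F((u))$ use only that $F$ is a field on which $\sigma$ is an automorphism.

Let $D$ and $D'$ have finite increasing filtrations stable under $\Phi$ and $\Phi'$. We filter $H=\Hom_F(D,D')$ by
$$H_m=\{h\mid hD_i\subset D'_{i+m}\text{ for all }i\}.$$
The semilinear bijection $\Theta(h)=\Phi'h\Phi^{-1}$ preserves each $H_m$. We extend it to series by $\Theta(u^ih)=u^{qi}\Theta(h)$.

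\begin{proposition}\label{constant}
For $B=F((u))$ and for $B=\cR$, the functor $D\mapsto D_B$ is fully faithful.
\end{proposition}

\begin{proof}
Put $n=\sum u^{-j}N_j$ and $n'=\sum u^{-j}N'_j$. A morphism $D_B\to D'_B$ is a series $g=\sum g_iu^i\in B\otimes H$ with
\begin{equation}\label{morph}
g-\Theta(g)=n'\Theta(g)-gn .
\end{equation}
Suppose that $g_i\in H_m$ for all $i\neq0$. Composition with $N_j$ or $N'_j$ maps $H_m$ to $H_{m-1}$. So modulo $H_{m-1}$ the right side of \eqref{morph} is $\sum_{j\in J}u^{-j}(N_j'\Theta(g_0)-g_0N_j)$. Comparing coefficients modulo $H_{m-1}$ gives $g_{qi}\equiv\Theta(g_i)$ for $i\neq0$, and $g_i\equiv0$ for $i\in J$. Hence $g_i\equiv0$ for $i>0$.

For $i<0$ we get $g_{q^ai}\equiv\Theta^a(g_i)$ for all $a\geq0$. If $g_i\not\equiv0$, these classes are non-zero, which is impossible in $F((u))$. Their norms decay at most exponentially in $a$, which is impossible in $\cR$, where $|g_{q^ai}|\rho^{q^ai}\to0$ for some $\rho<1$. Thus $g_i\in H_{m-1}$ for all $i\neq0$. By descending induction $g=g_0$. Now \eqref{morph} says that $g_0$ commutes with $\Phi$ and the $N_j$.
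\end{proof}

\begin{proposition}\label{normal}
Every unipotent $\vp$-module over $F((u))$ is isomorphic to some $D_{F((u))}$.
\end{proposition}

\begin{proof}
Split the filtration linearly. The module becomes $F((u))\otimes D$ for a filtered $(D,\Phi)$, with $\vp=(1+n)(\sigma\otimes\Phi)$ and $n\in F((u))\otimes H_{-1}$. Here $H=\mathrm{End}_F(D)$. Put $S_m=H_m+\sum_{j\in J}u^{-j}H_m$. The map $1-\Theta$ is bijective on $uF[[u]]\otimes H_m$, and $u^{-qi}h$ is congruent to $u^{-i}\Theta^{-1}(h)$ modulo the image of $1-\Theta$. Hence
$$F((u))\otimes H_m=S_m+(1-\Theta)\big(F((u))\otimes H_m\big).$$
For $m\leq-1$ and $g\in F((u))\otimes H_m$, conjugation by $1+g$ changes $n$ to $n+g-\Theta(g)$ modulo $F((u))\otimes H_{m-1}$. So by descending induction on $m$ we can arrange that $n=n_0+\sum_{j\in J}u^{-j}n_j\in S_{-1}$. Now replace $\Phi$ by $(1+n_0)\Phi$ and put $N_j=n_j(1+n_0)^{-1}$.
\end{proof}

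\begin{lemma}\label{lift}
Let $\Lambda$ be a finite free $F[[u]]$-module with a semilinear endomorphism $\vp$, and put $W=\bigcap_n\vp^n(\Lambda/u\Lambda)$. Then $W\subset\Lambda/u\Lambda$ lifts to an $F$-linear $\vp$-equivariant map $W\to\Lambda$.
\end{lemma}

\begin{proof}
The map $\vp$ is bijective on $W$. For $w\in W$ let $w_n\in\Lambda$ lift $\vp^{-n}(w)$. Since $\vp^n(u\Lambda)\subset u^{q^n}\Lambda$, the sequence $\vp^n(w_n)$ has a limit independent of the choices. This defines the map.
\end{proof}

\begin{proposition}\label{triangular}
Every $\vp$-module $M$ over $F((u))$ becomes unipotent over $F((u^{1/e}))$ for some $e$ prime to $p$.
\end{proposition}

\begin{proof}
We use induction on the rank. Let $M'$ be the $\vp$-submodule generated by some $m\neq0$, of rank $r$. Then $m,\dots,\vp^{r-1}m$ is a basis of $M'$, and so is $\vp m,\dots,\vp^rm$. Write $m=\sum_{i=1}^rb_i\vp^i(m)$ and put
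$$s=\min_i\ \ord_u(b_i)/(q^i-1).$$
The denominator of $s$ is prime to $p$. After adjoining $u^s$ and replacing $m$ by $u^sm$, all the $b_i$ are integral and one of them is a unit.

On the dual of $M'$ use the coordinates $y_i(\lambda)=\lambda(\vp^{i-1}m)$. Then
$$\vp(y_1,\dots,y_r)=\Big(\sum b_i\sigma(y_i),\ \sigma(y_1),\dots,\sigma(y_{r-1})\Big).$$
This preserves the standard lattice. Let $t$ be the largest index such that $b_t$ is a unit. On the reduction of the lattice, the first $t$ coordinates define a quotient on which $\vp$ is bijective. By Lemma \ref{lift}, the dual of $M'$ has a non-zero constant submodule. So $M'$ has a non-zero constant quotient $M'/M''$. Now apply the induction hypothesis to $M''$ and $M/M'$.
\end{proof}

\begin{lemma}\label{dwork}
Base change from $\vp$-modules over $\cM$ to $\vp$-modules over $F((u))$ is fully faithful.
\end{lemma}

\begin{proof}
Let $P\in\GL_d(\cM)$ have a pole of order at most $a\geq0$ at $u=0$. Let $y\in F((u))^d$ satisfy $y=P\sigma(y)$. We must show that $y\in\cM^d$. Choose $n$ with $(q-1)n>a$. Write $y=y'+y''$, where $y'$ is a vector of Laurent polynomials and $y''\in u^nF[[u]]^d$. The operator $P\sigma$ raises the $u$-adic order on $u^nF[[u]]^d$. Hence
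$$y''=\sum_{j\geq0}(P\sigma)^j(b),\qquad b=P\sigma(y')-y'\in\cM^d\cap u^nF[[u]]^d.$$
For small $\rho$ and $w\in u^nF[[u]]^d$ we have $|P\sigma(w)|_\rho\leq C\rho^{(q-1)n-a}|w|_\rho$, with $C$ independent of $\rho$. So $y$ is meromorphic on a small disc $|u|\leq\rho$. The equation $y=P\sigma(y)$ then shows that it is meromorphic on $|u|\leq\rho^{1/q^j}$ for every $j$.
\end{proof}

\section{The connection $\nabla$ and the monodromy theorem}

\subsection{The iterative connection}
Define the Hasse derivatives by $\partial_i(\sum a_nu^n)=\sum\binom nia_nu^{n-i}$. They satisfy $|\partial_if|_\rho\leq\rho^{-i}|f|_\rho$. The Taylor map
$$\partial=\sum\partial_i\ep^i:\cR\to\cR[[\ep]],\qquad f(u)\mapsto f(u+\ep),$$
is a ring homomorphism, and it extends to $\cQ$. On the image of $\sigma^n$ it is the identity modulo $\ep^{q^n}$.

Let $M$ be a $\vp$-module over $B=\cR$ or $\cQ$. Then $M=B\otimes_{\sigma^n(B)}\vp^n(M)$ for every $n$. Hence there is a unique $\partial$-semilinear map $\nabla=\sum\nabla_i\ep^i:M\to M[[\ep]]$ such that
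$$\nabla(m)\equiv m\bmod\ep^{q^n}\qquad\text{for all }n\geq0\text{ and }m\in\vp^n(M)$$
(cf.\ \cite{MP}). It is compatible with morphisms, duals and tensor products. Write $\nabla\be=\be T$ with $T=\sum T_i\ep^i$. If $P_n=P\sigma(P)\cdots\sigma^{n-1}(P)$ is the matrix of $\vp^n$, then
\begin{equation}\label{taylor}
T_i=P_n\,\partial_i(P_n^{-1})\qquad\text{for }i<q^n.
\end{equation}

\begin{definition}\label{defnabla}
Let $\cR\{\ep\}$ be the ring of series $\sum f_i\ep^i$ with the following property: all $f_i$ lie in one $\cR_{\rho_0}$, and for each $\rho\in[\rho_0,1)$ there is $C$ with $|f_i|_\rho\leq C^{i+1}$ for all $i$. A $\vp$-module over $\cR$ is a \emph{$(\vp,\nabla)$-module} if $T$ has entries in $\cR\{\ep\}$.
\end{definition}

In characteristic zero the Taylor series of every connection over the Robba ring has this property. The ring $\cR\{\ep\}$ contains $\partial(\cR)$. A matrix over it with constant term $1$ is invertible over it. So the definition does not depend on $\be$, and it is stable under duals, tensor products and direct summands.

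\begin{lemma}\label{tame}
\begin{enumerate}
\item $D_\cR$ is a $(\vp,\nabla)$-module for every $(\vp,N)$-isocrystal $D$.
\item Let $\cR'$ be the Robba ring in $u'=u^{1/e}$, with $e$ prime to $p$. Extension and restriction of scalars along $\cR\subset\cR'$ preserve $(\vp,\nabla)$-modules.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Here $P$ and $P^{-1}$ are polynomials in $u^{-1}$. So for each $\rho$ there is $C$ with $|P_n^{\pm1}|_\rho\leq C^{q^n}$ for all $n$. Apply \eqref{taylor} with $i<q^n\leq qi$.

(2) The elements $u'^{\,j}$ with $0\leq j<e$ form a basis of $\cR'$ over $\cR$, and so do their $q$-th powers. Hence restriction of scalars preserves $\vp$-modules. The Taylor variables are related by
$$\ep=(u'+\ep')^e-u'^{\,e},\qquad \ep'=u'\big((1+\ep/u)^{1/e}-1\big).$$
Both series have coefficients of at most exponential growth. So they identify $\cR'\{\ep'\}$ with $\bigoplus_{j<e}u'^{\,j}\cR\{\ep\}$, compatibly with the Taylor maps. Since $\ep$ and $\ep'$ generate the same ideal, the connections agree by uniqueness.
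\end{proof}

\begin{lemma}\label{nopole}
Let $M$ be a $(\vp,\nabla)$-module. Every $m\in\cQ\otimes M$ with $\nabla m=m$ lies in $M$. In particular, $M\mapsto\cQ\otimes M$ is fully faithful on $(\vp,\nabla)$-modules.
\end{lemma}

\begin{proof}
The coordinate vector $y$ of $m$ satisfies $\partial(y)=T^{-1}y$. Choose $\rho$ such that $y$ has entries in $\Frac\cR_\rho$ and all coefficients of $T^{-1}$ have entries in $\cR_\rho$. Suppose $y$ has a pole of order $h>0$ at a point $a\in\overline F$ of this annulus. Then every $\partial_i(y)$ has a pole of order at most $h$ at $a$. Let $i$ be the largest power of $p$ dividing $h$. Then $\binom{-h}{i}\neq0$ in $\FF_p$, so $\partial_i(y)$ has a pole of order $h+i$. This is a contradiction, and hence $y\in\cR_\rho^d$.

For the last assertion apply this to the internal Hom. A vector fixed by $\vp$ is fixed by $\nabla$.
\end{proof}

\begin{proposition}\label{sub}
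The functor $D\mapsto D_\cQ$ is fully faithful. Every $\vp$-stable subspace of $D_\cQ$ equals $D'_\cQ$ for a unique subobject $D'\subset D$.
\end{proposition}

\begin{proof}
The first assertion follows from Proposition \ref{constant} and Lemmas \ref{tame} and \ref{nopole}. Let $W\subset D_\cQ$ be $\vp$-stable. It is a $\vp$-module, so it is stable under the $\nabla_i$.

Suppose first that all $N_j$ vanish, so that $\nabla=\partial\otimes1$. Take the reduced echelon basis of $W$ with respect to a basis of $D$. For a vector $w$ in it and $i>0$, the vector $\partial_i(w)\in W$ vanishes at all pivots, so it is zero. By Lemma \ref{nopole} the entries of $w$ lie in $\cR$. As they are killed by all $\partial_i$ with $i>0$, they lie in $F$. So $W=D'_\cQ$ for a $\Phi$-stable subspace $D'$.

The $N_j$ vanish on a simple $(\vp,N)$-isocrystal. Hence our functor takes simple objects to simple objects. In general, if $W\neq0$, choose a simple $\vp$-submodule $W_0\subset W$. By the Jordan--H\"older theorem $W_0\simeq S_\cQ$ for a simple subquotient $S$ of $D$. The inclusion $S_\cQ\to D_\cQ$ comes from an inclusion $S\to D$. We conclude by induction, applied to $W/W_0\subset(D/S)_\cQ$.
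\end{proof}

\subsection{Moderate sections}
Let $M$ be a $\vp$-module over $\cR$ with a fixed basis. We call $m\in M$ \emph{moderate} if for every $\rho$ close enough to $1$ there is $C$ such that, for all $n\geq0$, the coordinates of $\vp^n(m)$ lie in $\cR_\rho$ and satisfy $|\vp^n(m)|_\rho\leq C^{q^n}$. If $m$ is moderate, then so is $\vp(m)$.

\begin{lemma}\label{pair}
If $m\in M$ and $m^*\in M^*$ are moderate, then $\langle m^*,m\rangle\in\cO[1/u]$.
\end{lemma}

\begin{proof}
Put $f=\langle m^*,m\rangle=\sum a_iu^i$. Then $\sigma^n(f)=\langle\vp^nm^*,\vp^nm\rangle$. So there are $\rho<1$ and $C$ with $|a_i|\rho^{iq^n}\leq C^{q^n}$ for all $i$ and $n$. Letting $n\to\infty$ gives $a_i=0$ whenever $\rho^i>C$.
\end{proof}

\begin{proposition}\label{moderate}
If $M$ is a $(\vp,\nabla)$-module, then its moderate elements span $\cQ\otimes M$.
\end{proposition}

\begin{proof}
Let $\pr:\widetilde\cR\to\cR$ be the map which keeps the terms with integral exponent. It is $\cR$-linear and does not increase $|\cdot|_\rho$. It induces a map $\pr:\widetilde\cR\otimes M\to M$.

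The operator $\Pi_n=\sum_{i<q^n}(-u)^i\partial_i$ on $\cR$ is $\sigma^n(\cR)$-linear. It fixes $1$, and it sends $u^j$ to $(u-u)^j=0$ for $0<j<q^n$. Thus it keeps exactly the terms whose exponent is divisible by $q^n$, and $\sigma^n\circ\pr=\Pi_n\circ\pr\circ\,\sigma^n$. For $i<q^n$, the operator $\nabla_i$ acts as $\partial_i$ on coordinates in the basis $\vp^n(\be)$. Hence
\begin{equation}\label{cartier}
\vp^n(\pr w)=\sum_{i<q^n}(-u)^i\,\nabla_i\big(\pr\vp^n(w)\big)\qquad\text{for }w\in\widetilde\cR\otimes M.
\end{equation}

Let $c$ be as in Theorem \ref{ample}. Let $\vp(w)=cw$ and $\alpha\in\ZZ[1/p]$, and put $m=\pr(u^\alpha w)$. By \eqref{cartier},
$$\vp^n(m)=c^n\sum_{i<q^n}(-u)^i\,\nabla_i\big(\pr(u^{q^n\alpha}w)\big).$$
Take $\rho$ so close to $1$ that $w$ has coordinates in $\widetilde\cR_\rho$ and all $T_i$ have entries in $\cR_\rho$. Then $\pr(u^{q^n\alpha}w)$ has coordinates in $\cR_\rho$, of norm at most $\rho^{q^n\alpha}|w|_\rho$. Moreover
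$$\nabla_i(\be y)=\be\sum_{a+b=i}T_a\,\partial_b(y).$$
So $\nabla_i$ preserves $\be\,\cR_\rho^d$, with operator norm at most $C_1^{i+1}$ for a constant $C_1$. These two estimates show that $m$ is moderate.

Suppose $\lambda\in M^*$ kills all moderate elements. Then $\pr(u^\alpha\lambda(w))=0$ for every $\alpha$, so $\lambda(w)=0$. This holds for all eigenvectors $w$, and Theorem \ref{ample} gives $\lambda=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
By Proposition \ref{moderate} we can choose bases $(m_j)$ of $\cQ\otimes M$ and $(m_i^*)$ of $\cQ\otimes M^*$ consisting of moderate elements. The Frobenius matrix in the basis $(m_j)$ is
$$\big(\langle m_i^*,m_j\rangle\big)^{-1}\big(\langle m_i^*,\vp m_j\rangle\big).$$
By Lemma \ref{pair} it lies in $\GL_d(\cM)$. Hence $\cQ\otimes M=\cQ\otimes_\cM M_0$ for a $\vp$-module $M_0$ over $\cM$.

By Propositions \ref{triangular} and \ref{normal}, after replacing $u$ by some $u^{1/e}$ we have $F((u))\otimes M_0\simeq D_{F((u))}$. By Lemma \ref{dwork} we get $M_0\simeq D_\cM$, and therefore $\cQ\otimes M\simeq D_\cQ$. Both $M$ and $D_\cR$ are $(\vp,\nabla)$-modules over the new Robba ring, by Lemma \ref{tame}. So Lemma \ref{nopole} gives $M\simeq D_\cR$. Uniqueness follows from Proposition \ref{constant}.
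\end{proof}

\section{Weak admissibility and semistable Galois representations}

\subsection{The module $\cL(\uD)$}
Let $\uD=(D,\fq)$ be a $(\vp,N)$-isocrystal with Hodge--Pink structure, of dimension $d$. Fix a basis of $D$ and let $P_D\in\GL_d(F[u^{-1}])$ be the matrix of $\vp_D$. Let $\fq_n$ be the $\hO_n$-lattice spanned by $\vp_D^n(\fq)$. We define
$$\cL(\uD)=\{w\in\cM\otimes_FD\mid w\text{ is regular outside the }x_n,\text{ and }w\in\fq_n\text{ for all }n\geq0\}.$$
This is the module of sections of a vector bundle on the disc, so it is free of rank $d$ over $\cO$. Since $P_D$ is invertible at every $x_n$, all the $\fq_n$ have the same elementary divisors. Hence
\begin{equation}\label{detL}
\cL(\uD)[1/\ell]=\cO[1/\ell]\otimes D,\qquad\det\cL(\uD)=\ell^{-t_H(\uD)}\cO\otimes\det D.
\end{equation}
By construction, the matrix of $\vp_D$ in a basis of $\cL(\uD)$ is invertible at all points other than $0$ and $x_0$. Thus it lies in
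\begin{equation}\label{poles}
\GL_d(\cO[1/g]),\qquad g=u(z-\zeta).
\end{equation}
The factor $u$ of $g$ can be omitted if all $N_j$ vanish, and the factor $z-\zeta$ can be omitted if $\fq=\fp_D$. In particular $\cL(\uD)_\cR:=\cR\otimes\cL(\uD)$ is a $\vp$-module.

\begin{proposition}\label{wa}
The functor $\uD\mapsto\cL(\uD)_\cR$ is fully faithful. The $\vp$-module $\cL(\uD)_\cR$ is \'etale if and only if $\uD$ is weakly admissible.
\end{proposition}

\begin{proof}
By Proposition \ref{sub}, a morphism $\cL(\uD)_\cR\to\cL(\uD')_\cR$ comes from a unique morphism $f:D\to D'$. It is defined on some annulus, so $f(\fq_n)\subset\fq'_n$ for large $n$. Since $\sigma^n:\hO_0\to\hO_n$ is faithfully flat, we get $f(\fq)\subset\fq'$.

The determinant of $1+\sum u^{-j}N_j$ is $1$. So by \eqref{detL} and \eqref{ell}, Frobenius acts on a generator of $\det\cL(\uD)$ by $((z-\zeta)/z)^{t_H(\uD)}\det\Phi$. As $z-\zeta$ is a unit of $K[[z]]$, we obtain
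$$\deg\cL(\uD)_\cR=t_N(\uD)-t_H(\uD).$$
Let $\uD'$ be a subobject with the induced lattice. Each $\fq'_n$ is a direct summand of $\fq_n$. So $\cL(\uD')$ is a subbundle of $\cL(\uD)$, and $\cL(\uD')_\cR$ is saturated. A saturated submodule is determined by its span over $\cQ$. Hence, by Proposition \ref{sub}, all saturated $\vp$-submodules arise in this way. The result now follows from Theorem \ref{slope}.
\end{proof}

\subsection{The equivalence of categories}
\begin{proof}[Proof of Theorem \ref{thm2}]
Let $\uD$ be weakly admissible. By Proposition \ref{wa} and Theorem \ref{slope}, $\cL(\uD)_\cR$ descends canonically to an \'etale $\vp$-module $M^\dagger$ over $\cE^\dagger$. Let $V(\uD)$ be the representation attached to $\cE\otimes M^\dagger$. The functor $\uD\mapsto V(\uD)$ is fully faithful, by the same two results and Lemma \ref{daggerff}. We show that its essential image consists of the semistable representations. Then $\bD_{\st}$ is its quasi-inverse.

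By Lemma \ref{factor}(1), $\cL(\uD)$ and $M^\dagger$ have a common basis. By \eqref{poles} and the equality $\cO\cap\cE^\dagger=\fS[1/z]$, the Frobenius matrix in this basis lies in $\GL_d(\fS[1/zg])$. So the $\fB$-span $\fM$ of the basis is a meromorphic local shtuka with $V(\fM)=V(\uD)$. We have $F((u))\otimes\fM=D_{F((u))}$, so $\fM$ is semistable. If $\fq=\fp_D$, we may take $g=u$, and $\fM$ has no leg. If all $N_j$ vanish, we may take $g=z-\zeta$, and $V(\uD)$ is crystalline by Lemma \ref{factor}(2).

Conversely, let $\fM$ be semistable, with Frobenius matrix $P$. By Proposition \ref{normal} and Lemma \ref{dwork} there is an isomorphism $\cM\otimes\fM\simeq D_\cM$ for some $D$. Its matrix $Y\in\GL_d(\cM)$ satisfies $YP=P_D\,\sigma(Y)$, and hence
$$Y=(P_D)_n\,\sigma^n(Y)\,P_n^{-1}\qquad\text{for all }n.$$
The matrix $Y$ is invertible on a small punctured disc. So $\sigma^n(Y)$ is invertible at any given non-zero point once $n$ is large. Therefore $Y$ is invertible outside $0$ and the $x_n$. Put $\fq=Y\hO_0^d$. Since $P$ is invertible at $x_n$ for $n\geq1$, induction gives $Y\hO_n^d=\fq_n$. Thus, for $\uD=(D,\fq)$,
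\begin{equation}\label{compare}
\cO[1/u]\otimes_\fB\fM=\cL(\uD)[1/u].
\end{equation}
In particular $\cL(\uD)_\cR=\cR\otimes\fM$ is \'etale. So $\uD$ is weakly admissible and $V(\uD)=V(\fM)$.

If $\fM$ has no leg, then $Y$ is also invertible at $x_0$, so $\fq=\fp_D$. Finally, a crystalline representation comes from a shtuka with $P\in\GL_d(F[[u]])$. By Lemma \ref{lift} this shtuka is constant over $F((u))$. So it is semistable and all $N_j$ vanish.
\end{proof}

For example, the Carlitz shtuka $\vp(\be)=(z-\zeta)\be$ gives $D=F\cdot\ell\be$, with $\Phi(\ell\be)=z\,\ell\be$ and $\fq=(z-\zeta)^{-1}\fp_D$. This is the object found in \cite{Ha,PS}.

\begin{corollary}\label{ff}
For a fixed leg, the functor $\fM\mapsto V(\fM)$ is fully faithful on all meromorphic local shtukas.
\end{corollary}

\begin{proof}
A morphism of representations gives a matrix over $\cE$, and we must show that its entries lie in $\fB$. Since $\fB[u^{1/e}]\cap\cE=\fB$, Proposition \ref{triangular} allows us to assume that both shtukas are semistable. The entries then lie in $\cE^\dagger$ by Lemma \ref{daggerff}. They lie in $\cO[1/u]$ by Proposition \ref{wa} and \eqref{compare}.
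\end{proof}

\section{De Rham representations and bounded ramification}

\subsection{De Rham representations}
\begin{proof}[Proof of Theorem \ref{thm3}]
The $q^m$-th power map is an $\FF_q$-isomorphism $K(u^{1/eq^m})\to K_e$. It takes $\zeta$ to $\zeta^{q^m}$ and induces the canonical identification of Galois groups. So (b) is equivalent to:
\begin{enumerate}
\item[(b$'$)] $V$ is semistable over some $K_e$ for some leg $\zeta^{q^m}$.
\end{enumerate}
By \eqref{ell}, replacing $\zeta$ by $\zeta^{q^m}$ changes $\ell$ only by a unit of $\cR$. So it does not affect (a). Proposition \ref{triangular} shows that (c) implies (b$'$).

Assume (a). By Theorem \ref{thm1}, after passing to some $K_e$ we have $\bD_{\rig}(V)[1/\ell]\simeq D_\cR[1/\ell]$. Choose $\rho$ such that this isomorphism has a matrix $Y\in\GL_d(\cR_\rho[1/\ell])$, and $\bD_{\rig}(V)$ has Frobenius matrix $P\in\GL_d(\cR_\rho)$. Let $x_m$ be the first of the points $x_n$ in this annulus, and put $\fq=Y\hO_m^d$. This is a Hodge--Pink structure on $D$ for the leg $\zeta^{q^m}$. The relation $YP=P_D\sigma(Y)$ shows that $Y\hO_{m+n}^d$ is spanned by $\vp_D^n(\fq)$ for all $n\geq0$. Hence $\bD_{\rig}(V)=\cL(D,\fq)_\cR$. This module is \'etale. So $(D,\fq)$ is weakly admissible and $V\simeq V(D,\fq)$, which proves (b$'$).

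Assume (b$'$), with semistable shtuka $\fM'$ over $K_e$. Let $\cR'$ be the Robba ring in $u^{1/e}$. By \eqref{compare} and \eqref{detL}, we have $\cR'[1/\ell]\otimes\fM'=D_{\cR'}[1/\ell]$. Viewed over $\fB$, the module $\fM'$ is a meromorphic local shtuka for $\mathrm{Ind}_{G_{K_e}}^{G_K}V$. Viewed over $\cR$, the module $D_{\cR'}$ is a $(\vp,\nabla)$-module by Lemma \ref{tame}.

Since $p\nmid e$, the representation $V$ is the image of a projector on the induced representation. By Corollary \ref{ff} this projector acts on $\fM'$. By Lemma \ref{nopole} it then preserves $D_{\cR'}$. Its two images $\fM$ and $\cN$ are free, because $\fB$ is a principal ideal domain and $\cR$ is a B\'ezout domain. We have $V=V(\fM)$ and $\cR[1/\ell]\otimes\fM=\cN[1/\ell]$. This proves (c) and (a).
\end{proof}

\subsection{Bounded ramification}
We recall two facts about a finite Galois extension $K'/K$ with group $G$.

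First, its different has valuation $\int_{-1}^\infty(1-1/|G^s|)\,ds$ (cf.\ \cite[Chapter IV]{Se}).

Second, let $m$ be a positive integer. Suppose that $K'$ embeds over $K$ in every finite extension $K''$ for which there is an $R$-algebra map $\cO_{K'}\to\cO_{K''}/u^m$. Then $G^s=1$ for $s>m$. This is Fontaine's criterion (\cite[Proposition 1.5]{Fo}; cf.\ also \cite{Yo}).

\begin{proof}[Proof of Theorem \ref{thm4}]
Bounded ramification is unaffected by a tame extension. So the second assertion follows from the first, by Proposition \ref{triangular} and Theorem \ref{thm2}(2).

Suppose $V$ has bounded ramification. Choose a stable $\FF_q[[z]]$-lattice $\Lambda\subset V$. Let $L_n$ be the splitting field of $\Lambda/z^n$, with Galois group $G_n$. By the first fact there is an integer $c$ such that $u^c$ lies in the different of $L_n/K$ for every $n$. Put
$$\fM_n=(\cO_{L_n}\otimes_{\FF_q}\Lambda/z^n)^{G_n},\qquad\fM^+=\varprojlim\fM_n=(\cO_{K^{\sep}}[[z]]\otimes\Lambda)^{G_K}.$$
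By Galois descent $\fM_n$ is a free $R$-module of rank $nd$, where $d=\dim V$.

For $n'\geq n$ choose $b\in\cO_{L_{n'}}$ of trace $u^c$. Lift $w\in\fM_n$ to $\tilde w\in\cO_{L_{n'}}\otimes\Lambda/z^{n'}$. Then $\sum_{g\in G_{n'}}g(b\tilde w)\in\fM_{n'}$ lifts $u^cw$. So the images of the $\fM_{n'}$ in $\fM_n$ contain $u^c\fM_n$, and therefore they stabilize. Hence the image of $\fM^+$ in $\fM_n$, which is $\fM^+/z^n\fM^+$, contains $u^c\fM_n$. Now $\fM^+$ is $z$-adically complete and has no $z$-torsion. So the case $n=1$ shows that it is free of rank $d$ over $\fS$.

Let $(b_i)$ be an $R$-basis of $\cO_{L_n}$ and let $(b_i^*)$ be its trace dual. Then $u^cb_i^*$ is integral, and
$$w=\sum_ib_i^*\sum_{g\in G_n}g(b_iw)\qquad\text{for }w\in\Lambda/z^n.$$
Hence $u^{2c}\Lambda/z^n$ lies in the $\cO_{K^{\sep}}$-span of the image of $\fM^+$. Let $Y$ express a basis of $\fM^+$ in terms of a basis of $\Lambda$. Since $n$ was arbitrary, both $Y$ and $u^{2c}Y^{-1}$ have entries in $\cO_{K^{\sep}}[[z]]$. So $P=Y^{-1}\sigma(Y)$ lies in $\GL_d(\fS[1/u])$. Thus $\fM^+[1/uz]$ is a shtuka for $V$ with no leg.

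Conversely, let $V$ come from a shtuka with no leg. By Lemma \ref{factor}(2) we may assume that $u^cP^{\pm1}$ have entries in $\fS$ for some integer $c\geq0$. The solutions of $y=P\sigma(y)$ in $K^{\sep}[[z]]^d$ form a lattice $\Lambda\subset V$. Expanding in powers of $z$, we identify $\Lambda/z^n$ with the set of solutions $y\in(K^{\sep})^{nd}$ of an equation $y=B\sigma(y)$, where $u^cB^{\pm1}$ are integral. A non-zero solution has $-c\leq v(y)\leq c$. After multiplying $y$ by $u^c$, the equation becomes
\begin{equation}\label{scaled}
y=B'\sigma(y),\qquad u^{qc}B'\text{ integral},
\end{equation}
and its non-zero solutions have $0\leq v(y)\leq2c$.

Put $m=(q+2)c+1$, and let $\eta:\cO_{L_n}\to\cO_{K''}/u^m$ be an $R$-algebra map. For a solution $y$, let $y'$ lift $\eta(y)$. Then $r=B'\sigma(y')-y'$ has $v(r)\geq2c+1$. The map $B'\sigma$ raises the valuation of such vectors by at least $1$. Hence
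$$y''=y'+\sum_{j\geq0}(B'\sigma)^j(r)$$
is a solution of \eqref{scaled} over $K''$, and $v(y''-y')>2c$. If $y_1\neq y_2$ are solutions, then some coordinate of $y_1-y_2$ divides $u^{2c}$. So $v(y_1'-y_2')\leq2c$ and $y_1''\neq y_2''$. Thus all solutions of \eqref{scaled} are defined over $K''$, and $L_n$ embeds in $K''$. Since $m$ does not depend on $n$, Fontaine's criterion shows that $G_K^s$ acts trivially on $V$ for $s>m$.
\end{proof}

\begin{example}\label{exirr}
Let $D=Fd_1\oplus Fd_2$ with $\Phi d_1=zd_1$, $\Phi d_2=z^{-1}d_2$, $N_1d_1=0$, $N_1d_2=d_1$, and $N_j=0$ for $j>1$. The only proper non-zero subobject is $Fd_1$, which has $t_N=1$. So $(D,\fp_D)$ is weakly admissible and gives a representation $V$ of bounded ramification. Over any finite separable extension, the constituents of $\bD_{\st}(V)$ still have $t_N=\pm1$. A stable line would have bounded ramification, and hence $t_N=0$ after a tame extension. So $V$ is irreducible on every open subgroup of $G_K$. It is not potentially unramified, since an unramified representation has a Frobenius matrix in $\GL_d(\fS)$ and so has only the slope $0$.
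\end{example}

\section{The cases of Anderson modules and of global fields}

\subsection{Anderson modules with arbitrary reduction}
We use the notation introduced before Theorem \ref{thm5}. Let $\sigma_0=\mathrm{id}\otimes\mathrm{Frob}_{q_0}$ on $A\otimes_{\FF_{q_0}}K$, and let $\mathcal{J}$ be the ideal generated by the $a\otimes1-1\otimes\theta(a)$. An \emph{$A$-motive} over $K$ is a finite projective $A\otimes K$-module $M$ with an isomorphism $\tau:\sigma_0^*M\to M$ outside $\mathcal{J}$. For a maximal ideal $\lambda\subset A$, let $H_\lambda(M)$ be its rational $\lambda$-adic realization (cf.\ \cite{HK}).

Put $\mathcal{F}=\Frac(A\otimes k)$. Suppose that $\lambda$ has degree $f$ and that an embedding $A/\lambda\subset k$ is given. For $\lambda=\fp$ we use the one induced by $\theta$. A uniformizer $z_\lambda$ then gives an embedding $\mathcal{F}\subset F_\lambda:=k((z_\lambda))$. We apply the preceding sections with $q_0^f$ and $z_\lambda$ in place of $q$ and $z$.

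\begin{theorem}\label{motive}
Let $M$ be an $A$-motive over $K$. Then $H_\fp(M)$ is de Rham. After replacing $K$ by some $K_e$, there is a $(\vp,N)$-isocrystal $D(M)$ over $(\mathcal{F},\sigma_0)$ with the following properties, for every $\lambda$ as above.
\begin{enumerate}
\item $H_\lambda(M)$ is semistable, with $\fq=\fp_D$ if $\lambda\neq\fp$.
\item Let $D_\lambda$ be the $(\vp,N)$-isocrystal of $H_\lambda(M)$. Then $(D_\lambda)_{F_\lambda((u))}$ is obtained from $(D(M)_{\mathcal{F}((u))},\vp^f)$ by extension of scalars. In particular $D_\lambda\simeq F_\lambda\otimes D(M)$ if $f=1$.
\end{enumerate}
\end{theorem}

\begin{proof}
We follow the construction of the local shtuka of $M$ in \cite[Section 2]{HK}. Consider the map $A\otimes K\to k[[u,z_\lambda]][1/u]$ given by the embedding of $A/\lambda$. It takes $\sigma_0^f$ to $\sigma$.

Let $0\leq i<f$. Unless $\lambda=\fp$ and $i=0$, there is $a\in A$ such that $a\otimes1-1\otimes\theta(a)^{q_0^i}$ maps to a series with non-zero constant term. So $\sigma_0^i(\mathcal{J})$ generates the unit ideal. In the remaining case $\mathcal{J}$ generates $(z-\zeta)$. Hence $\fM_\lambda=\fB\otimes M$, with $\vp=\tau^f$, is a meromorphic local shtuka. It has leg $\zeta$ if $\lambda=\fp$, and no leg otherwise. It is \'etale over $\cE$ because $z-\zeta$ is a unit of $K[[z]]$.

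The $\lambda$-adic completion of $A\otimes K^{\sep}$ is a product of $f$ copies of $K^{\sep}[[z_\lambda]]$, which $\sigma_0$ permutes cyclically. Therefore $V(\fM_\lambda)=H_\lambda(M)$. By Theorem \ref{thm3}, $H_\fp(M)$ is de Rham.

Now apply Propositions \ref{triangular} and \ref{normal} to the $\vp$-module $(\mathcal{F}((u))\otimes M,\tau)$. After a tame extension it has the form $D(M)_{\mathcal{F}((u))}$. The $\vp$-module $F_\lambda((u))\otimes\fM_\lambda$ is obtained from it by iterating $\vp$ and extending scalars, so it is unipotent. This gives (1), by Theorem \ref{thm2}, and the first part of (2). The last assertion follows from Proposition \ref{constant}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm5}]
The motive $M(E)$ is an $A$-motive of rank $r$, and $H_\fp(M(E))\simeq V_\fp(E)^*$ by Anderson's duality (cf.\ \cite[\S1.8]{And}, \cite{HK}). Now apply Theorems \ref{motive} and \ref{thm2}.
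\end{proof}

\begin{example}
The operators $N_j$ already occur for Drinfeld modules. Let $A=\FF_q[z]$, and let $z$ act on $E$ by $\zeta+\tau+u\tau^2$. Then $M(E)$ has rank $2$ and is generated by an element $m$ with
$$(z-\zeta)m=\vp(m)+u\,\vp^2(m).$$
Suppose all $N_j$ vanish over some $K_e$. Then $\vp$ multiplies the $u$-adic order on $F((u^{1/e}))\otimes D$ by $q$. So a non-zero solution of this equation has order $0$ or $-1/(q^2-q)$. The second value does not lie in $\frac1e\ZZ$. Hence $m$ has order $0$, and its constant term $\bar m$ satisfies $\Phi\bar m=z\bar m$. The image of $m$ in $F((u^{1/e}))\otimes(D/F\bar m)$ is then a solution of positive order, so it is zero. This contradicts the fact that $m$ generates.
\end{example}

\subsection{Global representations}
\begin{proof}[Proof of Theorem \ref{thm6}]
For a closed point $x\in X$ we write $\fS_x=\hO_{X,x}[[z]]$ and let $u_x$ be a uniformizer.

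Let $V$ be the realization of a motive $M$ with leg $\zeta^{q^m}$. Then $\fS_x[1/u_xz]\otimes M$ is a meromorphic local shtuka for $V$ at $x$. If $x$ is a zero of $\zeta$, then $V$ is de Rham at $x$ by Theorem \ref{thm3}. Otherwise $z-\zeta^{q^m}$ is a unit of $\fS_x[1/u_x]$, and $V$ has bounded ramification at $x$ by Theorem \ref{thm4}. The motive is defined over $\cO_X(U)\otimes\FF_q[[z]]$ for some dense affine open $U$ on which $\zeta$ is a unit. For $x\in U$ we can then take $P\in\GL_d(\fS_x)$. The equations $y=P\sigma(y)$ modulo $z^n$ are finite \'etale over $\hO_{X,x}$, so $V$ is unramified at $x$.

Conversely, assume the local conditions. Choose a stable lattice $\Lambda\subset V$ and a dense open $U\subset X$ on which $V$ is unramified and $\zeta$ is a unit. Put $\bD(\Lambda)=(L^{\sep}[[z]]\otimes\Lambda)^{G_L}$. By \'etale descent, $\cO_U\otimes\Lambda/z^n$ defines a vector bundle $\mathcal{V}_n$ on $U\times\operatorname{Spec}\FF_q[z]/z^n$. It has an isomorphism $\vp:\sigma^*\mathcal{V}_n\to\mathcal{V}_n$, and its generic fibre is $\bD(\Lambda)/z^n$.

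For $x\notin U$, Theorems \ref{thm3} and \ref{thm4} provide a meromorphic local shtuka for $V$ at $x$, either with a leg $\zeta^{q^m}$ or with no leg. Pulling a shtuka back by $\sigma$ raises $m$ by one and does not change the representation. So we may use the same $m$ at all these points. By Lemma \ref{factor}(2), $L_x[[z]]\otimes\bD(\Lambda)$ has a basis with Frobenius matrix in
$$\GL_d\big(\fS_x[1/u_x(z-\zeta^{q^m})]\big).$$
The $\fS_x$-spans of these bases extend the $\mathcal{V}_n$ to a compatible system of vector bundles on $X\times\operatorname{Spec}\FF_q[z]/z^n$. For some $h$, the maps $(z-\zeta^{q^m})^h\vp^{\pm1}$ have poles bounded by a divisor of $X$ which does not depend on $n$.

By Grothendieck's existence theorem, the bundles and the two maps come from $X\times\operatorname{Spec}\FF_q[[z]]$. Restricting to $\operatorname{Spec}(L\otimes\FF_q[[z]])$, we obtain a motive with leg $\zeta^{q^m}$ whose $z$-adic completion is $\bD(\Lambda)$. Its realization is $V$.
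\end{proof}

\end{document}
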